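# Asymptotics for the non-integer high moments of random multiplicative functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Harper determined the order of magnitude of $\mathbb E|\sum_{n\le x}f(n)|^{2q}$ for Steinhaus and Rademacher random multiplicative functions and real $q>1$. An asymptotic formula was known only for integer $q$. We prove one for every fixed real $q>1$ in both models, including at the golden-ratio transition. We also prove an asymptotic formula for the pseudomoments of the zeta function of every positive order, and for the large deviation probabilities of Steinhaus sums. The proofs adapt the localisation method that Wong used for the tail of Gaussian multiplicative chaos.

## 1. Introduction

A Steinhaus random multiplicative function $f$ is completely multiplicative, with the $f(p)$ independent and uniform on the unit circle. A Rademacher one is multiplicative and supported on squarefree integers, with the $f(p)$ independent and uniform on $\{\pm1\}$. Put
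$$X=\frac1{\sqrt x}\sum_{n\le x}f(n),\qquad X_*=\sum_{n\le x}\frac{f(n)}{\sqrt n},\qquad L=\log x,\qquad \ell=\log\log x .$$
Let $\varphi=(1+\sqrt5)/2$, and let $\gamma$ be Euler's constant.

### 1.1 Previous results

**High moments.** For integer $q$, Harper, Nikeghbali and Radziwiłł [HNR] and Heap and Lindqvist [HL] found asymptotics for $\mathbb E|X|^{2q}$ by counting solutions of multiplicative equations. For fixed real $q>1$, Harper [H2, Theorems 1 and 2] proved
$$\mathbb E|X|^{2q}\asymp\begin{cases}L^{(q-1)^2}&\text{Steinhaus, or Rademacher with }q<\varphi,\\ L^{(q-1)^2}\,\ell&\text{Rademacher, }q=\varphi,\\ L^{q(2q-3)}&\text{Rademacher, }q>\varphi.\end{cases}\tag{1.1}$$
He remarks there that he does not know how to prove an asymptotic when $q$ is not a fixed natural number. Gorodetsky and Wong [GW] have since obtained Steinhaus asymptotics for $0<q<1$ from a limit law for $\ell^{1/4}X$. That law does not determine the moments with $q>1$, which come from rare events.

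**Pseudomoments.** For Steinhaus $f$, the quantity
$$\mathbb E|X_*|^{2q}=\lim_{T\to\infty}\frac1T\int_0^T\Big|\sum_{n\le x}n^{-1/2-it}\Big|^{2q}dt$$
is the $2q$-th pseudomoment of $\zeta$. Conrey and Gamburd [CG] found its asymptotics for integer $q$. Work of Bondarenko, Heap and Seip [BHS], of Bondarenko, Brevig, Saksman, Seip and Zhao [BBSSZ], and of Gerspach [G] gives
$$\mathbb E|X_*|^{2q}\asymp L^{q^2}\qquad(q>0).\tag{1.2}$$

**Tails.** Harper [H2, Corollary 1] proved $\mathbb P(|X|>\lambda)\ll\lambda^{-2}e^{-(\log\lambda)^2/\ell}$ for $2\le\lambda\le\sqrt L$. His lower bounds [H1] match this up to a factor $\ell^{O(1)}$.

### 1.2 New results

Let $B$ be a complex Brownian motion with $\mathbb E|B_v|^2=v$, and let $B^0$ be a standard real Brownian motion. For fixed $q>0$, define continuous processes on $\mathbb R$ by
$$\mathcal H(u)=\exp\int_0^1(e^{-iuv}-1)\Big(\frac{dB_v}{\sqrt v}+\frac{q\,dv}{v}\Big),$$
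$$\mathcal H_0(u)=\exp\Big\{\int_0^1(e^{-iuv}-1)\Big(\frac{dB^0_v}{\sqrt v}+\frac{2q\,dv}{v}\Big)-\int_0^1(e^{-2iuv}-1)\frac{dv}{2v}\Big\}.$$
Set
$$\mathcal I=\int|\mathcal H(u)|^2du,\qquad \rho=\frac1{2\pi}\int\mathcal H(u)e^{iu}du,$$
$$\rho_0=\frac1\pi\int\mathcal H_0(u)e^{iu}du,\qquad \rho_*=\frac1\pi\int\mathcal H(u)\frac{\sin u}u\,du .$$
Each integral means the limit in probability of the integral over $[-U,U]$. We prove that these limits exist wherever they are used. The arithmetic factors are
$$\mathfrak a(q)=\prod_p(1-1/p)^{q^2}\sum_{m\ge0}\frac{d_q(p^m)^2}{p^m},$$
$$\mathfrak b(q,t)=\prod_p(1-1/p)^{q^2}\,|1-p^{-1-2it}|^{q^2-q}\;\frac{|1+p^{-1/2-it}|^{2q}+|1-p^{-1/2-it}|^{2q}}2 ,$$
where $d_q(n)$ denotes the Dirichlet coefficients of $\zeta^q$. Write $\binom{2q}q=\Gamma(2q+1)/\Gamma(q+1)^2$.

**Theorem 1.** For every real $q>1$, the number $\beta(q)=2\pi e^{\gamma q^2}\,\mathbb E\big[|\rho|^{2q}/\mathcal I\big]$ is finite and positive. For Steinhaus $f$, as $x\to\infty$,
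$$\mathbb E|X|^{2q}\sim C_{\rm St}(q)\,L^{(q-1)^2},\qquad C_{\rm St}(q)=\mathfrak a(q)\,\beta(q)\,\frac{\Gamma(2q-1)}{\Gamma(q)^2}.$$

**Theorem 2.** Let $f$ be Rademacher.

(a) If $1<q<\varphi$, then
$$\mathbb E|X|^{2q}\sim\binom{2q}q\frac{\beta(q)}{2\pi}\left(\int_0^\infty\frac{\mathfrak b(q,t)\,|\zeta(1+2it)|^{q^2-q}}{(1/4+t^2)^q}\,dt\right)L^{(q-1)^2}.$$

(b) If $q=\varphi$, then
$$\mathbb E|X|^{2q}\sim\binom{2q}q\frac{4^q\beta(q)\,\mathfrak b(q,0)}{4\pi}\,L^{(q-1)^2}\,\ell .$$

(c) If $q>\varphi$, then $0<\mathbb E|\rho_0|^{2q}<\infty$ and
$$\mathbb E|X|^{2q}\sim\mathfrak b(q,0)\,e^{\gamma q(2q-1)}\,\mathbb E|\rho_0|^{2q}\;L^{q(2q-3)} .$$

**Theorem 3.** Let $f$ be Steinhaus. For every real $q>0$ we have $0<\mathbb E|\rho_*|^{2q}<\infty$ and
$$\mathbb E|X_*|^{2q}\sim\mathfrak a(q)\,e^{\gamma q^2}\,\mathbb E|\rho_*|^{2q}\;L^{q^2}.$$

**Theorem 4.** Let $f$ be Steinhaus and fix $\alpha>0$. If $\log\lambda=\alpha\ell+O(\sqrt\ell)$, then
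$$\mathbb P(|X|>\lambda)\sim\frac{C_{\rm St}(1+\alpha)}{2(1+\alpha)\sqrt{\pi\ell}}\cdot\frac{e^{-(\log\lambda)^2/\ell}}{\lambda^2}.$$

Theorem 1 and [GW] together give the asymptotics of every fixed positive moment of a Steinhaus sum, the case $q=1$ being trivial. For integers $q\ge2$, comparison with [HNR, HL] shows that $q^{q-1}\beta(q)$ is the volume of the Birkhoff polytope. We do not evaluate the Brownian expectations in closed form, and we do not treat $q$ growing with $x$.

### 1.3 Method

Building on Rhodes and Vargas [RV], Wong [W] finds the tail of a Gaussian multiplicative chaos in four steps:

1. Multiply and divide by the total mass, which roots the field at a random point.
2. Discard the part of the field away from the root.
3. Replace the local field by a universal reference field.
4. Recover the tail from a smooth transform by a Tauberian argument.

We follow this scheme, rooting at the mass of a random Euler product. Assiotis and Najnudel [AN] use rooting followed by a change of measure for moments of C$\beta$E partition functions. The ratio defining $\beta(q)$ resembles the formula of Dieker and Yakir [DY] for Pickands' constant.

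The new difficulty is that $X$ is an oscillatory integral, whose cancellation must be kept when $q$ is close to $1$. We do this with the decomposition by largest prime factor from [H2], carried out under the rooted measure (Lemmas 8 and 10). The splitting of Euler products in Lemma 5 is also in the spirit of [H2].

## 2. Euler products

Throughout, $q>0$ is fixed and $x$ is large. The constants $c,C>0$ may change from line to line and may depend on fixed exponents. We write $\omega(t)$ for $\log^C(3+|t|)$, with the same convention on $C$.

In the Steinhaus case put $\kappa=0$ and $e_p(t)=(1-f(p)p^{-1/2-it})^{-1}$. In the Rademacher case put $\kappa=1$ and $e_p(t)=1+f(p)p^{-1/2-it}$. For $1\le z\le y\le x$ define
$$F_{z,y}(t)=\prod_{z<p\le y}e_p(t),\qquad F_y=F_{1,y},\qquad F=F_x,\qquad m_y(t)=\mathbb E|F_y(t)|^{2q}.$$

The **tilted measure** is
$$d\mathbb P_t=\frac{|F(t)|^{2q}}{m_x(t)}\,d\mathbb P .$$
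Under $\mathbb P_t$ the $f(p)$ are still independent, and those with $z<p\le y$ are tilted by $|F_{z,y}(t)|^{2q}$. Taylor expansion gives
$$\log e_p(s)=f(p)p^{-1/2-is}+(\tfrac12-\kappa)f(p)^2p^{-1-2is}+O(p^{-3/2}),\tag{2.1}$$
$$\mathbb E_tf(p)=qp^{-1/2}(p^{it}+\kappa p^{-it})+O(1/p),\qquad \mathbb E_tf(p)^2=\kappa+O(p^{-1/2}).\tag{2.2}$$

Let $\Lambda_{z,y}(t)=\sum_{z<p\le y}\cos(t\log p)/p$. By Mertens' theorem,
$$|\Lambda_{z,y}(t)|\le\Lambda_{z,y}(0)=\log\frac{\log 2y}{\log 2z}+O(1).$$
We also use three standard estimates, for $y\ge2$.

* **(P1)** If $U\ge1$ and $|s-t|\log y\le U$, then $|\Lambda_{z,y}(s)-\Lambda_{z,y}(t)|\le2\log U+O(1)$.
* **(P2)** If $|t|\log 2z\ge1/2$, then $\exp|\Lambda_{z,y}(t)|\ll\omega(t)$.
* **(P3)** For all $t$, $\exp(-\Lambda_{z,y}(t))\ll\omega(t)$. For $|t|\le2$, $\exp\Lambda_{1,y}(t)\asymp\min(\log y,1/|t|)$.

For (P1), bound each term by $\min(2,|s-t|\log p)/p$. For (P2), estimate the primes with $\log p\le\log^3(3+|t|)$ trivially. By the prime number theorem with the classical error term, the others contribute $\int\cos(tv)\,dv/v+O(1)$ over a range where $|t|v\gg1$, and this is $O(1)$. For (P3), split the sum at $\log p=1/|t|$.

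**Lemma 1.** For a fixed number of bounded real $a_i$ and arbitrary real $t_i$, writing $\Lambda=\Lambda_{z,y}$,
$$\mathbb E\prod_i|F_{z,y}(t_i)|^{2a_i}\asymp\exp\Big\{\sum_{i,j}a_ia_j\big(\Lambda(t_i-t_j)+\kappa\Lambda(t_i+t_j)\big)-\kappa\sum_ia_i\Lambda(2t_i)\Big\}.$$
For bounded complex $a_i$, the upper bound holds with absolute values on both sides.

*Proof.* Exponentiate (2.1) and take expectations. The factor at $p$ is $1+O(p^{-3/2})$ plus the $p$-th term of the displayed exponent. The finitely many small primes give bounded factors, which are also bounded below when the $a_i$ are real. ∎

In the Steinhaus case this gives $m_y(t)\asymp(\log y)^{q^2}$. In the Rademacher case,
$$m_y(t)\asymp(\log y)^{q^2}\min(\log y,1/|t|)^{q^2-q}\quad(|t|\le1),\qquad m_y(t)\ll(\log y)^{q^2}\omega(t)\quad(|t|\ge1).\tag{2.3}$$

The same expansion shows that the products $\mathfrak a$ and $\mathfrak b$ converge absolutely, uniformly in $t$. Let $\zeta_x(s)=\prod_{p\le x}(1-p^{-s})^{-1}$. By Mertens' theorem, uniformly in $t$,
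$$m_x(t)\sim(e^\gamma L)^{q^2}\times\begin{cases}\mathfrak a(q)&\text{Steinhaus},\\ \mathfrak b(q,t)\,|\zeta_x(1+2it)|^{q^2-q}&\text{Rademacher}.\end{cases}\tag{2.4}$$

**Lemma 2.** Let $y\ge2$, $U\ge1$ and $|s-t|\log y\le U$. For fixed $A\ge1$,
$$\mathbb E_t\Big|\frac{F_{z,y}(s)}{F_{z,y}(t)}\Big|^{\pm A}\ll U^C,\qquad\Big\|\frac{F_{z,y}(s)}{F_{z,y}(t)}-1\Big\|_{L^A(\mathbb P_t)}\ll U^C|s-t|\log y .$$
The $s$-derivative of the ratio has $L^A(\mathbb P_t)$ norm $\ll U^C\log y$.

*Proof.* The first bound follows from Lemma 1 and (P1). The logarithmic derivative of $F_{z,y}(s)$ is a sum of independent terms of size $O(p^{-1/2}\log p)$. By (2.2), their means are $O(p^{-1}\log p)$. Hoeffding's inequality bounds every fixed norm of this sum by $O(\log y)$. Hölder's inequality gives the derivative bound, and integration gives the second bound. ∎

## 3. Reduction to an integral

We use the hypercontractive inequality [H2, Probability Result 1]. In both models, for each $A>0$ there is an integer $g$ such that
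$$\Big\|\sum_na_nf(n)\Big\|_{L^A(\mathbb P)}^2\le\sum_nd_g(n)|a_n|^2 .\tag{3.1}$$

Let $R=\exp(L^{1/4})$ and $y_j=x^{2^{-j}}$. Let $J$ be the least integer with $2^J\ge\sqrt L$, and put $w=y_J$, so that $\log w\asymp\sqrt L$. Define
$$\Delta_j=F_{y_{j-1}}-F_{y_j}=F_{y_j}\,(F_{y_j,y_j^2}-1),\qquad\tilde F=F-F_w=\sum_{j=1}^J\Delta_j .$$
When one index $j$ is under discussion, we write $y=y_j$ and $\eta=2^{-j}=\log y/L$. Finally, put
$$K(t)=\frac{x^{it}}{1/2+it},\qquad k(t)=|K(t)|,$$
$$\tilde X=\frac1{2\pi}\int_{-R}^R\tilde F(t)K(t)\,dt,\qquad\tilde X_*=\int_{-R}^R\tilde F(t)\frac{\sin Lt}{\pi t}\,dt .$$

**Lemma 3.** Every fixed $L^A(\mathbb P)$ norm of $X-\tilde X$ and of $X_*-\tilde X_*-F_w(0)$ is $O(R^{-c})$.

*Proof.* Let $P^+(n)$ be the largest prime factor of $n$. Apply the truncated Perron formula, or the truncated Dirichlet integral, term by term. Each difference is then a sum of two series.

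The first series runs over $P^+(n)\le w$. Its squared coefficients are $1_{n\le x}/x$ or $1_{n>x}/n$, and both are at most $n^{-1}(n/x)^{1/\log w}$. By (3.1), its squared norm is $\ll L^Ce^{-\sqrt L}$.

The second series runs over $w<P^+(n)\le x$ and has coefficients
$$\ll n^{-1/2}\min\big(1,(R|\log(x/n)|)^{-1}\big).$$
In (3.1), the terms with $|\log(x/n)|>R^{-1/2}$ contribute $\ll L^C/R$. By Cauchy–Schwarz, the remaining terms contribute
$$\ll\Big(\sum_{P^+(n)\le x}\frac{d_g(n)^2}n\Big)^{1/2}R^{-1/4}\ll L^CR^{-1/4}.\qquad∎$$

**Lemma 4.** For fixed $A>0$, for $y\ge w$ and for deterministic $h\in L^2[-R,R]$,
$$\Big\|\int_{-R}^R(F_{y,y^2}(t)-1)h(t)\,dt\Big\|^2_{L^A(\mathbb P)}\ll\frac1{\log y}\int|h|^2 .$$

*Proof.* Let $\hat h(v)=\int h(t)e^{-itv}dt$, and let $\mathcal N$ be the set of integers whose prime factors all lie in $(y,y^2]$. By (3.1) and $d_g(pn)\le g\,d_g(n)$, the left side is at most
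$$g\sum_{n\in\mathcal N}\frac{d_g(n)}n\sum_{y<p\le y^2}\frac{|\hat h(\log p+\log n)|^2}p .$$
Here $\sum_{n\in\mathcal N}d_g(n)/n\ll1$.

Since $R\le\sqrt y$, the Brun–Titchmarsh inequality gives $\sum_{p>y,\ \log p\in I}1/p\ll1/(R\log y)$ for every interval $I$ of length $1/R$. On any such interval,
$$\sup_I|\hat h|^2\ll R\int_I\big(|\hat h|^2+R^{-2}|\hat h'|^2\big).$$
Sum over a partition into such intervals and apply Plancherel's theorem. This bounds the inner sum by $O(\int|h|^2/\log y)$, uniformly in $n$. ∎

## 4. Decay away from the root

Let $D=\mathbb R$ in the Steinhaus case and $D=[0,\infty)$ in the Rademacher case. For $t\in D$ and $U\ge0$, put
$$M_y(t,U)=\log y\int_{s\in D,\ |s-t|\log y\ge U}\Big|\frac{F_y(s)}{F_y(t)}\Big|^2k(s)^2\,ds .$$
Define
$$\theta(r)=\begin{cases}r(2q-2-r)&0<r\le1,\\ r(2q-1-2r)&r\ge1.\end{cases}$$
This function is continuous. For $q>1$ we have $\theta(q-1)=\min\{(q-1)^2,\,q-1\}>0$.

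**Lemma 5.** Let $0<r\le q$, $e\le y\le x$ and $t\in D$. All integrals below are over $s\in D$. In the Rademacher case assume $q\ge1$, and if $r>1$ restrict the integrals further to $s\ge t$. Then for $1\le V\le\log y$,
$$\mathbb E_t\Big(\log y\int_{V\le|s-t|\log y\le2V}\Big|\frac{F_y(s)}{F_y(t)}\Big|^2ds\Big)^r\ll\omega(t)V^{-\theta(r)},\tag{4.1}$$
$$\mathbb E_t\Big(\log y\int_{|s-t|\ge1}\Big|\frac{F_y(s)}{F_y(t)}\Big|^2k(s)^2ds\Big)^r\ll\omega(t)(\log y)^{-\theta(r)}.\tag{4.2}$$
If $\theta(r)>0$, then for $0\le U\le\log y$,
$$\mathbb E_tM_y(t,U)^r\ll\omega(t)(1+U)^{-\theta(r)}.\tag{4.3}$$

*Proof.* For (4.1), take $z=y^{1/V}$ and $d\mu=\log y\,ds$. For (4.2), take $z=1$, $V=\log y$ and $d\mu=\log y\,k(s)^2ds$. Restrict $\mu$ to the range of integration. In both cases $\int\omega\,d\mu\ll V\omega(t)$ and $\exp\Lambda_{z,y}(0)\asymp V$.

Put $W=|F_{z,y}(t)|^{-2r}$ and $\Lambda=\Lambda_{z,y}$. By Lemma 1, $\log\mathbb E_t[W|F_{z,y}(s)|^{2b}]$ equals
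$$\begin{aligned}&(r^2-2qr+b^2)\Lambda(0)+2(q-r)b\big(\Lambda(s-t)+\kappa\Lambda(s+t)\big)\\&\qquad+\kappa(b^2-b)\Lambda(2s)-\kappa r(2q-1-r)\Lambda(2t)+O(1).\end{aligned}$$
The coefficient of $\Lambda(2t)$ is nonpositive, so (P3) controls that term. Taking $b=0$ gives
$$\mathbb E_t|F_{z,y}(t)|^{-2r}\ll\omega(t)\Big(\frac{\log2z}{\log2y}\Big)^{2qr-r^2},\tag{4.4}$$
and this holds for all $1\le z\le y\le x$.

Now take $b=\max(1,r)$ and $s$ in the support of $\mu$. Estimate (P2) applies to $\Lambda(s-t)$. When $\kappa=1$ it also applies to $\Lambda(s+t)$, since $s+t\ge|s-t|$. The term $\Lambda(2s)$ occurs only when $\kappa=1$ and $r>1$, and then $2s\ge|s-t|$. Hence
$$\mathbb E_t[W|F_{z,y}(s)|^{2b}]\ll\omega(t)\omega(s)V^{r^2-2qr+b^2}.$$

Let $G(s)=|F_z(s)/F_z(t)|^2\,|F_{z,y}(s)|^2$. By independence and Lemma 2, $\mathbb E_t[WG(s)^b]$ satisfies the same bound. The quantity to be estimated is $\mathbb E_t[W(\int G\,d\mu)^r]$.

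If $r\le1$, Hölder's inequality bounds it by
$$(\mathbb E_tW)^{1-r}\Big(\int\mathbb E_t[WG]\,d\mu\Big)^r\ll\omega(t)V^{r^2-2qr+2r}.$$
If $r>1$, it is at most
$$\mu(\mathbb R)^{r-1}\int\mathbb E_t[WG^r]\,d\mu\ll\omega(t)V^{2r^2-2qr+r}.$$
This proves (4.1) and (4.2).

For (4.3), sum over dyadic $V$, using subadditivity when $r\le1$ and Minkowski's inequality otherwise. Lemma 2 handles the range $|s-t|\log y\le1$. ∎

**Lemma 6.** For $q>1$, $1\le j\le J$ and $t_0\in D\cap[-R,R]$,
$$\mathbb E\Big|\int_{t_0}^R\Delta_j(t)K(t)\,dt\Big|^{2q}\ll(\log y)^{1-2q}\int_{t_0}^\infty m_y(t)k(t)^2\omega(t)\,dt .$$

*Proof.* Condition on the primes $p\le y$ and apply Lemma 4. With $\psi=|F_y|^2k^2/\log y$, the left side is
$$\ll\mathbb E\Big(\int_{t_0}^\infty\psi\Big)^q=q\int_{t_0}^\infty\mathbb E\Big[\psi(t)\Big(\int_t^\infty\psi\Big)^{q-1}\Big]dt .$$
The last expectation equals $(\log y)^{1-2q}k(t)^2m_y(t)\,\mathbb E_tM_y(t,0)^{q-1}$, with the integral defining $M_y$ restricted to $s\ge t$. Apply (4.3) with $r=q-1$. ∎

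## 5. The field near the root

Define
$$H(u)=\frac{F_{w,x}(t+u/L)}{F_{w,x}(t)}.$$

**Lemma 7.** Let $t=t_x$ be bounded. Under $\mathbb P_t$, the following limits hold in law, with the locally uniform topology for $H$.

1. In the Steinhaus case, $H\to\mathcal H$. Jointly, $(\log|F(t)|-q\ell)/\sqrt\ell$ tends to an independent $N(0,1/2)$ variable.
2. In the Rademacher case with $tL\to\infty$, $H\to\mathcal H$. Jointly, $\arg(F(t)K(t))$ tends to an independent uniform angle $\Theta$.
3. In the Rademacher case with $t=0$, $H\to\mathcal H_0$.

*Proof.* Tightness follows from $H(0)=1$, the derivative bound in Lemma 2, and Kolmogorov's criterion. By (2.1),
$$\log H(u)=\sum_{w<p\le x}\Big(\frac{f(p)}{p^{1/2+it}}(p^{-iu/L}-1)+(\tfrac12-\kappa)\frac{f(p)^2}{p^{1+2it}}(p^{-2iu/L}-1)\Big)+o(1).$$
The summands are independent and uniformly $O(w^{-1/2})$. By Lindeberg's theorem, it suffices to compute the limiting means and covariances.

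For $\psi\in C^1[0,1]$ with $\psi(0)=0$, and for bounded $\tau$, the prime number theorem gives
$$\sum_{w<p\le x}\frac{\psi(\log p/L)}{p^{1+i\tau}}=\int_0^1e^{-i\tau Lv}\psi(v)\frac{dv}v+o(1).\tag{5.1}$$
Write $\delta_u(v)=e^{-iuv}-1$. By (2.2) and (5.1), up to $o(1)$, the mean of $\log H(u)$ is
$$q\int_0^1\delta_u\frac{dv}v+\kappa\int_0^1e^{-2itLv}\big(q\delta_u-\tfrac12\delta_{2u}\big)\frac{dv}v .$$
The Hermitian and bilinear covariances of $\log H(u)$ and $\log H(u')$ are, respectively,
$$\int_0^1\delta_u\overline{\delta_{u'}}\,\frac{dv}v+o(1),\qquad\kappa\int_0^1e^{-2itLv}\delta_u\delta_{u'}\frac{dv}v+o(1).$$
When $tL\to\infty$, the oscillatory integrals tend to $0$ by the Riemann–Lebesgue lemma. This identifies the limit of $H$ in all three cases.

In case 1, $\log|F(t)|$ has mean $q\ell+O(1)$ and variance $\ell/2+O(1)$. Its covariance with $\log H(u)$ is $O_u(1)$. Lindeberg's theorem therefore gives the joint limit.

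In case 2, fix an integer $n\ne0$. Let $\Phi$ be $n\arg F(t)$ plus a fixed real linear combination of real and imaginary parts of finitely many $\log H(u)$. Then $\Phi=\sum_p\Phi_p$ with independent terms. The two values of $\Phi_p$ differ by
$$2p^{-1/2}\big(n\sin(t\log p)+O(\log p/L+1/p)\big),$$
and each has probability $1/2+O(p^{-1/2})$. Hence
$$|\mathbb E_te^{i\Phi}|\ll\exp\Big(-c\sum_{p\le x}\frac{\sin^2(t\log p)}p\Big).$$
The sum equals $\frac12(\Lambda_{1,x}(0)-\Lambda_{1,x}(2t))$, which tends to infinity by (P2) and (P3). So the angle is asymptotically uniform and independent of $H$. The deterministic rotation by $\arg K(t)$ does not affect this. ∎

From now until the end of Section 6, assume $q>1$. Put $D^R=D\cap[-R,R]$ and
$$Y=\frac1{2\pi}\int_{D^R}\tilde F(s)K(s)\,ds,\qquad Z=\frac{LY}{F(t)},\qquad M=M_x(t,0).$$
Thus $\tilde X=Y$ in the Steinhaus case and $\tilde X=2\operatorname{Re}Y$ in the Rademacher case. Define $Y_j$ and $Z_j$ by replacing $\tilde F$ with $\Delta_j$. The local approximations to $Z$ and $M$ are
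$$Z^U=\frac{K(t)}{2\pi}\int_{-U}^UH(u)e^{iu}du,\qquad M^U=k(t)^2\int_{-U}^U|H(u)|^2du .$$
They depend only on $t$ and on the $f(p)$ with $p>w$.

**Lemma 8 (removal of the distant part).** There are $c_0,c>0$ such that, if $1\le U\le L^{c_0}$ and $[t-U/L,t+U/L]\subset D^R$, then
$$\mathbb E_t\min\big(1,\,|Z-Z^U|+|M-M^U|\big)\ll\omega(t)U^{-c}.$$
Also, with $r=\min(1/2,q-1)$, we have $\mathbb E_t|Z|^{2r}\ll\omega(t)$ for all $t\in D$.

*Proof.* Put $\theta=\theta(r)>0$. Call the range $|s-t|>U/L$ far, and the rest near. By (4.3), $\mathbb E_t(M^{\rm far})^r\ll\omega(t)U^{-\theta}$.

Next,
$$Z_j^{\rm far}=\frac L{2\pi F_{y^2,x}(t)F_{y,y^2}(t)}\int_{\rm far}(F_{y,y^2}(s)-1)\frac{F_y(s)}{F_y(t)}K(s)\,ds .$$
We average $|Z_j^{\rm far}|^{2r}$ under $\mathbb P_t$ over three independent groups of primes.

* The primes $p>y^2$ give a factor $\ll\omega(t)\eta^{2qr-r^2}$, by (4.4).
* For $y<p\le y^2$, all fixed positive and negative moments of $|F_{y,y^2}(t)|$ are bounded. Cauchy–Schwarz removes both the tilt and this denominator. Lemma 4 then gives $\ll\eta^{-2r}M_y(t,\eta U)^r$, including the factor $L^{2r}$.
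* For $p\le y$, we apply (4.3).

The result is
$$\mathbb E_t|Z_j^{\rm far}|^{2r}\ll\omega(t)\,\eta^\theta(1+\eta U)^{-\theta}.$$
Since $2r\le1$, summing over $j$ gives $\mathbb E_t|Z^{\rm far}|^{2r}\ll\omega(t)(1+U)^{-\theta/2}$. This argument also allows $U=0$ and any $t\in D$, which proves the last assertion.

For the near part, with $s=t+u/L$,
$$Z^{\rm near}=\frac1{2\pi}\int_{-U}^U\frac{F_w(s)}{F_w(t)}\Big(H(u)-\frac1{F_{w,x}(t)}\Big)K(s)\,du .$$
Take $U\le L^{1/4}$. By Lemma 2, in every fixed $L^A(\mathbb P_t)$ we have $F_w(s)/F_w(t)=1+O(U/\sqrt L)$ and $H(u)=O(U^C)$. By (4.4) with exponent $1/2$, we have $\mathbb E_t|F_{w,x}(t)|^{-1}\ll\omega(t)L^{-3/8}$. Also $K(s)=K(t)e^{iu}+O(U/L)$. Using the independence of $F_w$ and $F_{w,x}$, and treating $M^{\rm near}$ with the same estimates, we get
$$\mathbb E_t|Z^{\rm near}-Z^U|+\mathbb E_t|M^{\rm near}-M^U|\ll\omega(t)U^CL^{-3/8}.$$
This is $\ll\omega(t)/U$ if $c_0$ is small enough. ∎

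**Corollary 9.** For $q>1$, the limits $\rho$ and $\mathcal I$ exist, and $0<\mathcal I<\infty$ almost surely. In cases 1 and 2 of Lemma 7,
$$\big(Z/K(t),\,M/k(t)^2\big)\to(\rho,\mathcal I)$$
in law under $\mathbb P_t$, jointly with the additional variable given there.

*Proof.* Take $f$ Steinhaus and $t=0$. Apply Lemma 8 to two fixed values $U<U'$, and let $x\to\infty$ using Lemma 7. This shows that the truncated integrals defining $\rho$ and $\mathcal I$ are Cauchy in probability. We have $\mathcal I>0$ because $\mathcal H$ is continuous and $\mathcal H(0)=1$. The convergence follows from Lemmas 7 and 8, letting first $x\to\infty$ and then $U\to\infty$. ∎

## 6. Localisation: Theorems 1, 2(a) and 2(b)

In this section, $f$ is Steinhaus with $q>1$, or Rademacher with $1<q\le\varphi$. Note that $q\le\varphi$ is equivalent to $q^2-q\le1$. Define
$$N=L^{1-2q}\int_Dm_x(t)k(t)^2dt,\qquad\nu_x(dt)=\frac{L^{1-2q}}N\,m_x(t)k(t)^2\,dt .$$
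Let $\mathbb Q$ be the law of the pair $(t,f)$ obtained by sampling $t\in D$ from $\nu_x$ and then $f$ from $\mathbb P_t$.

The estimates for $m_y$ in Section 2 show that the measures $\nu_x$ are tight, that $\nu_x(|t|<\ell/L)\to0$, and that
$$\int\omega\,d\nu_x\ll1,\qquad(\log y_j)^{1-2q}\int_Dm_{y_j}k^2\omega\,dt\ll2^{-j(q-1)^2}N.\tag{6.1}$$

By the definition of $M=M_x(t,0)$,
$$\int_D\frac{Lk(t)^2}{M}\,dt=\frac{\int_D|F|^2k^2}{\int_D|F|^2k^2}=1 .$$
Multiply by any bounded function $\Psi$ of $f$, take expectations, and change measure. This gives the **localisation identity**
$$\mathbb E\Psi=N\,\mathbb E_{\mathbb Q}\Big[\Big(\frac L{|F(t)|}\Big)^{2q}\frac\Psi M\Big].\tag{6.2}$$

**Lemma 10.** There is $\delta>0$ such that $\mathbb E_{\mathbb Q}(|Z|^{2q}/M)^{1+\delta}\ll1$.

*Proof.* Put $T_j=|Z_j|^{2q}/M$. By (6.2), Lemma 6 and (6.1),
$$\mathbb E_{\mathbb Q}T_j=\mathbb E|Y_j|^{2q}/N\ll\eta^{(q-1)^2}.\tag{6.3}$$

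We next prove a crude bound for a higher moment. Choose $\delta_0>0$ so that $r=(q-1)(1+\delta_0)$ satisfies $r\le q$ and $\theta(r)>0$. In the Rademacher case, also require $r\le1$.

Fix $t$ and condition on the primes $p\le y$. Write $M_y=M_y(t,0)$, and let $\mu$ be the probability measure on $D$ proportional to $|F_y(s)|^2k(s)^2ds$. By Jensen's inequality,
$$\frac{M_y}M=\eta\Big(\int\Big|\frac{F_{y,x}(s)}{F_{y,x}(t)}\Big|^2d\mu(s)\Big)^{-1}\le\int\Big|\frac{F_{y,x}(t)}{F_{y,x}(s)}\Big|^2d\mu(s).$$
By Lemma 1, every fixed $\mathbb P$-moment of $|F_{y,x}(s)|^{\pm1}$ is $\ll\eta^{-C}$, uniformly in $s$. The same holds for the density of the tilt on the primes in $(y,x]$. By Hölder's inequality, every fixed conditional $\mathbb P_t$-moment of $M_y/M$ is therefore $\ll\eta^{-C}$.

We also have
$$Z_j=\frac L{2\pi F_{y,x}(t)}\int_{D^R}(F_{y,y^2}(s)-1)\frac{F_y(s)}{F_y(t)}K(s)\,ds .$$
Lemma 4 and Hölder's inequality show that every fixed conditional $\mathbb P_t$-moment of $|Z_j|^2/M_y$ is $\ll\eta^{-C}$. Now
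$$T_j=M_y^{q-1}\cdot\Big(\frac{|Z_j|^2}{M_y}\Big)^q\cdot\frac{M_y}M .$$
By (4.3) and (6.1), it follows that
$$\mathbb E_{\mathbb Q}T_j^{1+\delta_0}\ll\eta^{-C}\,\mathbb E_{\mathbb Q}M_y^r\ll\eta^{-C}.\tag{6.4}$$

Interpolating between (6.3) and (6.4) gives $\mathbb E_{\mathbb Q}T_j^{1+\delta}\ll2^{-cj}$ for some small $\delta>0$. Sum the variables $Z_j/M^{1/(2q)}$ by Minkowski's inequality in $L^{2q(1+\delta)}(\mathbb Q)$. ∎

**Proof of Theorems 1, 2(a) and 2(b).** Put $\Xi=L|\tilde X|/|F(t)|$. By (6.2),
$$\mathbb E|\tilde X|^{2q}=N\,\mathbb E_{\mathbb Q}[\Xi^{2q}/M].$$
In the Steinhaus case $\Xi=|Z|$. In the Rademacher case,
$$\Xi=2k(t)\,\big|\operatorname{Re}\big(e^{i\arg(F(t)K(t))}Z/K(t)\big)\big|.$$
In both cases $\Xi\le2|Z|$, so $\Xi^{2q}/M$ is uniformly integrable by Lemma 10.

Corollary 9 holds along every admissible sequence $t_x$. It therefore holds uniformly for $t\in D$ with $\ell/L\le|t|\le T$, for each fixed $T$. Along any subsequence on which $\nu_x$ converges to some $\nu$, the law of $\Xi^{2q}/M$ under $\mathbb Q$ thus converges to that of
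$$k(\tau)^{2q-2}\,|2\cos\Theta|^{2q\kappa}\,|\rho|^{2q}/\mathcal I,$$
where $\tau\sim\nu$, $\Theta$ and $(\rho,\mathcal I)$ are independent. Uniform integrability gives $\beta(q)<\infty$ and convergence of the expectations.

We have $\mathbb E|2\cos\Theta|^{2q}=\binom{2q}q$, and tightness gives $\int k^{2q-2}d\nu_x\asymp1$. With Lemma 3, we conclude that
$$\mathbb E|X|^{2q}=\Big(\binom{2q}q^{\kappa}\frac{\beta(q)}{2\pi e^{\gamma q^2}}+o(1)\Big)L^{1-2q}\int_Dm_x(t)k(t)^{2q}\,dt.\tag{6.5}$$

In the Steinhaus case, insert (2.4) and
$$\int_{\mathbb R}k(t)^{2q}\,dt=2\pi\,\frac{\Gamma(2q-1)}{\Gamma(q)^2}.$$
The lower bound in (1.1) then shows that $\beta(q)>0$. This proves Theorem 1.

In the Rademacher case, the prime number theorem gives
$$\zeta_x(1+2it)=\zeta(1+2it)\big(1+O_T(1/(tL))\big)\qquad(1/L\le t\le T).$$
If $q<\varphi$, then (2.3) justifies dominated convergence in (6.5), which proves Theorem 2(a).

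If $q=\varphi$, then $q^2-q=1$. Since $|\zeta(1+2it)|\sim1/(2t)$ as $t\to0^+$, and $\mathfrak b(q,\cdot)$ is continuous,
$$\int_0^\infty\mathfrak b(q,t)\,|\zeta_x(1+2it)|\,k(t)^{2q}dt\sim\tfrac12\,4^q\,\mathfrak b(q,0)\,\ell .$$
Here (2.3) shows that, for fixed $T$, the ranges $t<T/L$ and $t>1/T$ contribute $O_T(1)$. This proves Theorem 2(b). ∎

## 7. Root at the origin: Theorems 2(c) and 3

We treat two cases together.

* For Theorem 2(c), $f$ is Rademacher and $q>\varphi$. Put $\mathcal G=\mathcal H_0$, $h_x(u)=K(u/L)/(2\pi)$ and $h(u)=e^{iu}/\pi$.
* For Theorem 3, $f$ is Steinhaus and $q>0$. Put $\mathcal G=\mathcal H$ and $h_x(u)=h(u)=\sin u/(\pi u)$.

For a measurable set $E$, let $I_x(E)=\int_E\tilde F(u/L)h_x(u)\,du$. Then $I_x([-RL,RL])$ equals $L\tilde X$ in the first case and $\tilde X_*$ in the second.

**The near part.** For every fixed bounded $E$,
$$\frac{\mathbb E|I_x(E)|^{2q}}{m_x(0)}\to\mathbb E\Big|\int_E\mathcal G(u)h(u)\,du\Big|^{2q}.\tag{7.1}$$
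Indeed, by Lemma 2 the contribution of $F_w$ to $I_x(E)$ has $2q$-th moment $O(m_w(0))=o(m_x(0))$. The contribution of $F$ has $2q$-th moment
$$m_x(0)\,\mathbb E_0\Big|\int_E\frac{F_w(u/L)}{F_w(0)}H(u)h_x(u)\,du\Big|^{2q}.$$
By Lemmas 2 and 7, this integral converges in law to $\int_E\mathcal Gh$ and is bounded in every $L^A(\mathbb P_0)$. This gives (7.1).

**The far part.** We claim that for $1\le U\le L$,
$$\mathbb E|I_x(\{U<|u|\le RL\})|^{2q}\ll m_x(0)\,U^{-c}.\tag{7.2}$$
Let $I_{x,j}$ be the contribution of $\Delta_j$ to this integral. The functional $(\mathbb E|\cdot|^{2q})^{\min(1,1/(2q))}$ is subadditive, so it suffices to prove
$$\mathbb E|I_{x,j}|^{2q}\ll m_x(0)\,\eta^c(1+\eta U)^{-c}.\tag{7.3}$$

In the Rademacher case, $m_x(0)\asymp L^{2q^2-q}$. Conjugate symmetry, Lemma 6 with $t_0=U/L$, and (2.3) give
$$\mathbb E|I_{x,j}|^{2q}\ll L^{2q}(\eta L)^{q(2q-3)}(1+\eta U)^{-(q^2-q-1)}.$$
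Both $q(2q-3)$ and $q^2-q-1$ are positive for $q>\varphi$, so (7.3) follows.

In the Steinhaus case, return to the variable $s=u/L$ and put $V_0=\max(1,\eta U)$. By Lemma 4, the range $|s|>V_0/\log y$ has $2q$-th moment
$$\ll m_y(0)\,\mathbb E_0\Big(\frac1{\log y}\int_{|s|>V_0/\log y}\Big|\frac{F_y(s)}{F_y(0)}\Big|^2\frac{ds}{s^2}\Big)^q .$$
Apply (4.1) and (4.2) with $r=q$. The block $|s|\asymp V/\log y$ gives $\ll V^{-2q-\theta(q)}=V^{-\min(q,q^2)}$. The range $|s|\ge1$ gives the same bound with $V=\log y$. The total is $\ll m_y(0)V_0^{-\min(q,q^2)}$.

If $\eta U<1$, the range $U/L<|s|\le1/\log y$ remains. For $y'\in\{y,y^2\}$, integrating over this range gives
$$\int F_{y'}(s)\frac{\sin Ls}s\,ds=F_{y'}(0)\Big(\int\frac{\sin Ls}s\,ds+\int\Big(\frac{F_{y'}(s)}{F_{y'}(0)}-1\Big)\frac{\sin Ls}s\,ds\Big).$$
The first integral on the right is $O(1)$. By Lemma 2, the second is $O(1)$ in every $L^A(\mathbb P_0)$. So this range has $2q$-th moment $O(m_y(0))$. Since $m_y(0)\asymp\eta^{q^2}m_x(0)$, we obtain (7.3).

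**Conclusion.** Apply (7.1) to $E=\{U<|u|\le U'\}$ and use (7.2). This shows that $\int_{-U}^U\mathcal Gh$ is Cauchy in $L^{2q}$. So $\rho_0$, respectively $\rho_*$, exists and has a finite $2q$-th moment. Letting $x\to\infty$ and then $U\to\infty$ gives
$$\frac{L^{2q}\,\mathbb E|\tilde X|^{2q}}{m_x(0)}\to\mathbb E|\rho_0|^{2q},\qquad\text{respectively}\qquad\frac{\mathbb E|\tilde X_*|^{2q}}{m_x(0)}\to\mathbb E|\rho_*|^{2q}.$$
Now use Lemma 3, the bound $\mathbb E|F_w(0)|^{2q}=o(m_x(0))$, and (2.4). The constants are positive by (1.1) and (1.2). This proves Theorems 2(c) and 3. ∎

## 8. The tail: Theorem 4

Let $f$ be Steinhaus and put $q=1+\alpha$. We use the notation of Section 6, where now $\nu_x(dt)=k(t)^2dt/(2\pi)$. We pass through the Mellin transform. By (6.2),
$$\chi(\xi):=\frac{\mathbb E|\tilde X|^{2q+i\xi}}N=\mathbb E_{\mathbb Q}\Big[\Big(\frac{|F(t)|}L\Big)^{i\xi}G(Z,M)\Big],\qquad G(z,m)=\frac{|z|^{2q+i\xi}}m .$$
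By Theorem 1, $\chi(0)$ has a positive limit. By Lemma 7(1), Corollary 9 and Lemma 10, for each fixed real $v$,
$$e^{-iv\alpha\sqrt\ell}\,\chi(v/\sqrt\ell)=\chi(0)e^{-v^2/4}+o(1).\tag{8.1}$$

**Lemma 11.** Uniformly for $\xi$ in a fixed bounded set, $|\chi(\xi)|\ll e^{-\xi^2\ell/8}+L^{-c}$.

*Proof.* For $T\ge1$, let
$$G_T(z,m)=\frac{\min(|z|,T)^{2q+i\xi}}{\max(m,1/T)}.$$
Then $|G_T|\le|G|$. The supremum and the Lipschitz constant of $G_T$ are $O(T^C)$.

Restrict the integral defining $M$ to $[t,t+1/L]$. Jensen's inequality and Lemma 2 give $\mathbb E_tM^{-1}\ll k(t)^{-2}$. Hence $\mathbb E_{\mathbb Q}M^{-1/4}\ll\int k^{3/2}\ll1$. Together with the last assertion of Lemma 8, this gives
$$\mathbb Q\big(|Z|>T\text{ or }M<1/T\big)\ll T^{-c}.$$
By Lemma 10 and Hölder's inequality, $\mathbb E_{\mathbb Q}|G(Z,M)-G_T(Z,M)|\ll T^{-c}$.

Take $U=L^{c_0}$. Since $\nu_x(|t|>R-1)\ll1/R$, Lemma 8 gives
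$$\mathbb E_{\mathbb Q}|G_T(Z,M)-G_T(Z^U,M^U)|\ll T^CU^{-c}.$$
Choose $T$ to be a sufficiently small power of $L$, and put $G'=G_T(Z^U,M^U)$. Then $\mathbb E_{\mathbb Q}|G(Z,M)-G'|\ll L^{-c}$, and in particular $\mathbb E_{\mathbb Q}|G'|\ll1$.

Given $t$, the variable $|F_{w,x}(t)|^{i\xi}G'$ is independent of $F_w(t)$. By Lemma 1 with $a_1=q+i\xi/2$,
$$\big|\mathbb E_t|F_w(t)|^{i\xi}\big|\ll(\log w)^{-\xi^2/4}\ll e^{-\xi^2\ell/8}.$$
The lemma follows. ∎

**Proof of Theorem 4.** Write $\log\lambda=\alpha\ell+h\sqrt\ell$, with $h$ bounded. Let $\psi$ be continuous and integrable, with compactly supported Fourier transform. By Fourier inversion,
$$\frac{\sqrt\ell}N\,\mathbb E\Big[|\tilde X|^{2q}\psi\Big(\log\frac{|\tilde X|}\lambda\Big)\Big]=\frac1{2\pi}\int\hat\psi\Big(\frac v{\sqrt\ell}\Big)\lambda^{-iv/\sqrt\ell}\chi\Big(\frac v{\sqrt\ell}\Big)dv .$$
By Lemma 11, the range $|v|>V$ contributes $O(e^{-cV^2})+O(\sqrt\ell\,L^{-c})$. On $|v|\le V$, use (8.1) and bounded convergence. Letting $V\to\infty$, we obtain
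$$\frac{\sqrt\ell}N\,\mathbb E\Big[|\tilde X|^{2q}\psi\Big(\log\frac{|\tilde X|}\lambda\Big)\Big]=\chi(0)\,\frac{e^{-h^2}}{\sqrt\pi}\int\psi+o(1).\tag{8.2}$$

Let $\psi_0(u)=e^{-2qu}1_{u>0}$. By Graham and Vaaler [GV], for each $\varepsilon>0$ there are functions $\psi_\pm$ of the above kind with $\psi_-\le\psi_0\le\psi_+$ and $\int(\psi_+-\psi_-)<\varepsilon$. So (8.2) also holds for $\psi_0$. For this choice, the expectation on the left is $\lambda^{2q}\,\mathbb P(|\tilde X|>\lambda)$.

Since $N\chi(0)\sim C_{\rm St}(q)L^{\alpha^2}$, we get
$$\mathbb P(|\tilde X|>\lambda)\sim\frac{C_{\rm St}(q)}{2q\sqrt{\pi\ell}}\,L^{\alpha^2}\lambda^{-2q}e^{-h^2}=\frac{C_{\rm St}(q)}{2q\sqrt{\pi\ell}}\cdot\frac{e^{-(\log\lambda)^2/\ell}}{\lambda^2}.$$
By Lemma 3, $\mathbb P(|X-\tilde X|>1)$ is smaller than every negative power of $L$. Applying the last formula at $\lambda\pm1$ completes the proof. ∎

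## References

[AN] T. Assiotis, J. Najnudel, *Moments of CβE field partition function, Sine$_\beta$ correlations and stochastic zeta*, arXiv:2602.08739.

[BBSSZ] A. Bondarenko, O. F. Brevig, E. Saksman, K. Seip, J. Zhao, *Pseudomoments of the Riemann zeta function*, Bull. London Math. Soc. 50 (2018).

[BHS] A. Bondarenko, W. Heap, K. Seip, *An inequality of Hardy–Littlewood type for Dirichlet polynomials*, J. Number Theory 150 (2015).

[CG] B. Conrey, A. Gamburd, *Pseudomoments of the Riemann zeta-function and pseudomagic squares*, J. Number Theory 117 (2006).

[DY] A. B. Dieker, B. Yakir, *On asymptotic constants in the theory of extremes for Gaussian processes*, Bernoulli 20 (2014).

[G] M. Gerspach, *Low pseudomoments of the Riemann zeta function and its powers*, arXiv:1909.10224.

[GV] S. W. Graham, J. D. Vaaler, *A class of extremal functions for the Fourier transform*, Trans. Amer. Math. Soc. 265 (1981).

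[GW] O. Gorodetsky, M. D. Wong, *On the limiting distribution of sums of random multiplicative functions*, arXiv:2508.12956.

[H1] A. J. Harper, *Moments of random multiplicative functions, I: Low moments, better than squareroot cancellation, and critical multiplicative chaos*, Forum Math. Pi 8 (2020).

[H2] A. J. Harper, *Moments of random multiplicative functions, II: High moments*, Algebra Number Theory 13 (2019). Numbering as in arXiv:1804.04114.

[HL] W. Heap, S. Lindqvist, *Moments of random multiplicative functions and truncated characteristic polynomials*, arXiv:1505.03378.

[HNR] A. J. Harper, A. Nikeghbali, M. Radziwiłł, *A note on Helson's conjecture on moments of random multiplicative functions*, arXiv:1505.01443.

[RV] R. Rhodes, V. Vargas, *The tail expansion of Gaussian multiplicative chaos and the Liouville reflection coefficient*, Ann. Probab. 47 (2019).

[W] M. D. Wong, *Universal tail profile of Gaussian multiplicative chaos*, Probab. Theory Related Fields 177 (2020).
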